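\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\def\AA{\mathfrak A}
\def\BB{\mathfrak B}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\C{\mathcal C}
\def\H{\mathcal H}
\def\K{\mathcal K}
\def\L{\mathcal L}
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\P{\mathcal P}
\def\R{\mathcal R}
\def\V{\mathcal V}
\def\Z{\mathcal Z}
\def\E{\mathbf E}
\def\tensor{\mathbin{\bar\otimes}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\title{On Tensor Products of Maximal Injective\\ von Neumann Subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\BB_i$ be a maximal injective von Neumann subalgebra of $\M_i$, $i=1,2$. We prove that if $\M_1$ and $\M_2$ have separable preduals, then $\BB_1\tensor\BB_2$ is maximal injective in $\M_1\tensor\M_2$. The algebras may be of any type, and no normal conditional expectation is assumed. This settles, for all separable von Neumann algebras, a question raised by Popa in 1983 and recently answered by Cui and Ma for separable type ${\rm II}_1$ factors. The main step shows that maximal injectivity itself produces a normal state which can replace the trace. For tracial von Neumann algebras we also remove the separability assumption and allow infinitely many tensor factors.
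\end{abstract}

\section{Introduction}

A von Neumann subalgebra $\BB$ of a von Neumann algebra $\M$ is \emph{maximal injective} if $\BB$ is injective and no larger von Neumann subalgebra of $\M$ is injective. Such subalgebras are singular, and even completely singular in the sense of Fang (\cite{Fa2}, Proposition 3.2). In~\cite{Po1}, Popa proved that the generator MASAs of free group factors are maximal injective, and he asked the following question (Problem 4.5(1)): if $\BB_i$ is maximal injective in $\M_i$, $i=1,2$, is $\BB_1\tensor\BB_2$ maximal injective in $\M_1\tensor\M_2$?

Popa posed the question for type ${\rm II}_1$ factors. Since the work of Ge and Kadison it has been studied for general von Neumann algebras, and it is stated in that form in~\cite{CFRW}. Ge and Kadison~\cite{G-K} gave a positive answer when $\BB_2=\M_2$ is an injective factor. Str\u{a}til\u{a} and Zsid\'o~\cite{S-Z} allowed $\BB_2=\M_2$ to be any injective algebra, if $\M_1$ is separable (has separable predual). Fang~\cite{Fa1} treated the case when $\M_1$ is separable and $\BB_1$ has atomic center. For diffuse centers, Shen~\cite{Sh} treated generator MASAs, and Cameron, Fang, Ravichandran and White~\cite{CFRW} treated type ${\rm I}$ subalgebras of finite algebras under an asymptotic orthogonality assumption. Very recently, Cui and Ma~\cite{C-M} answered the question for all separable type ${\rm II}_1$ factors.

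The proof in~\cite{C-M} depends on the trace. It uses the trace preserving expectation onto an intermediate algebra, the trace of a basic construction, and the tensor product formula of~\cite{FSWW} for normalizing groupoids. That formula is false for infinite algebras (\cite{FSW}, Example 1.2). Nor can one simply replace the trace by a suitable state on $\M_i$. In section 2.3 we describe a maximal injective subalgebra of a type ${\rm II}_\infty$ factor whose center is diffuse and lies in the centralizer of no normal state of the factor.

Our main result, proved in section 4.1, is that \emph{Popa's question has a positive answer for all separable von Neumann algebras}. Section 2 contains preparations. In section 3 we prove the key new fact: the center of a maximal injective subalgebra does lie in the centralizer of a faithful normal state on each of the injective algebras which arise in the problem. In section 4.2 we give a different argument for subalgebras with normal conditional expectations. It shows that \emph{the tensor product of any family of maximal injective subalgebras of tracial von Neumann algebras is maximal injective}, with no separability assumption. Infinite tensor products were considered before for generator and radial MASAs in~\cite{Sh,Ga}.

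We use throughout Fang's idea~\cite{Fa1,Fa2} of passing to commutants. As in~\cite{CFRW,C-M}, the main proof ends with a reduction to the normalizing groupoid. We do not settle the case of algebras which are neither separable nor finite. There even the following question from~\cite{Fa1} remains: if $\BB$ is maximal injective in $\M$ and $\A$ is abelian, must $\BB\tensor\A$ be maximal injective in $\M\tensor\A$?

\section{On maximal injectivity and minimal injective extensions}

\subsection{Passing to commutants}

Von Neumann subalgebras contain the identity. Conditional expectations are not assumed normal unless we say so. We write $\vee$ for the generated von Neumann algebra and $[\,\cdot\,]$ for the closed linear span. A \emph{symmetry} is a self-adjoint unitary operator. If $\Z\subseteq\M$, a functional $\varphi$ on $\M$ is \emph{$\Z$-central} if $\varphi(aX)=\varphi(Xa)$ for all $a\in\Z$ and $X\in\M$.

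Injectivity passes to commutants, direct sums, tensor products, images under normal $*$-homomorphisms, ranges of conditional expectations, and weak closures of directed unions. Tomita's commutation theorem gives
\begin{equation}\label{tomita}
(\M_1\tensor\M_2)\cap(\N_1\tensor\N_2)=(\M_1\cap\N_1)\tensor(\M_2\cap\N_2).
\end{equation}
For these facts, and for direct integrals and modular theory, see~\cite{Ta}.

Following~\cite{Fa1}, an injective von Neumann algebra $\AA\supseteq\N$ is a \emph{minimal injective extension} of $\N$ if no proper injective von Neumann subalgebra of $\AA$ contains $\N$. Thus $\BB$ is maximal injective in $\M$ if and only if $\BB'$ is a minimal injective extension of $\M'$.

\begin{Lemma}[\cite{Fa1}, Lemma 1.1 and Corollary 1.4]\label{rigid}\leavevmode
\begin{enumerate}
\item If $\BB$ is maximal injective in $\M$, then $\BB'\cap\M$ is the center of $\BB$.
\item Let $\AA$ be a minimal injective extension of $\N$, and let $p,q$ be central projections in $\AA$. If $\theta$ is a $*$-isomorphism from $\AA p$ onto $\AA q$ and $\theta(Xp)=Xq$ for all $X\in\N$, then $p=q$ and $\theta$ is the identity.
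\end{enumerate}
\end{Lemma}

The next lemma is contained in Lemma 2.2 of~\cite{Fa1}.

\begin{Lemma}\label{induced}
Let $\BB_i\subseteq\M_i\subseteq\B(\H_i)$, $i=1,2$, and suppose that $\BB_2'\cap\M_2$ is the center $\Z_2$ of $\BB_2$. Let $\L$ be injective, with $\BB_1\tensor\BB_2\subseteq\L\subseteq\M_1\tensor\M_2$. Then
\[
\P_1=\L'\cap(I\otimes\M_2')'=\L'\cap(\BB_1'\tensor\Z_2)
\]
is injective and contains $\M_1'\otimes I$.
\end{Lemma}
\begin{proof}
We have $\M_1'\tensor\M_2'\subseteq\L'\subseteq\BB_1'\tensor\BB_2'$, so the second equality follows from~\eqref{tomita}. A conditional expectation from $\B(\H_1\otimes\H_2)$ onto $\L'$ is a bimodule map over $I\otimes\M_2'$. Hence it maps the injective algebra $\B(\H_1)\tensor\Z_2$ onto its subalgebra $\P_1$.
\end{proof}

\subsection{Tensor products with abelian algebras}

We call $\M$ \emph{tracial} if it has a faithful normal tracial state. The separable case of the following theorem is due to Str\u{a}til\u{a} and Zsid\'o (\cite{S-Z}, Theorem 6.7; see also \cite{Fa1}, Theorem 2.5).

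\begin{Theorem}\label{abelian}
Let $\BB$ be maximal injective in $\M$, where $\M$ is separable or tracial, and let $\A$ be an abelian von Neumann algebra. Then $\BB\tensor\A$ is maximal injective in $\M\tensor\A$. Equivalently, $\BB'\tensor\A$ is a minimal injective extension of $\M'\tensor\A$.
\end{Theorem}
\begin{proof}
Represent $\A=C(\Omega)$ as a MASA on a Hilbert space $\K$. The two statements are then equivalent by taking commutants. We prove the first one when $\M$ has a faithful normal tracial state $\tau$.

Let $\M$ act on $\H=L^2(\M,\tau)$, with trace vector $\zeta$ and conjugation $J$. For $T\in\B(\H)\tensor\A$ and $\omega\in\Omega$, define $T(\omega)\in\B(\H)$ by
\[
\psi(T(\omega))=\big((\psi\otimes{\rm id})(T)\big)(\omega),\qquad\psi\in\B(\H)_*.
\]
The map $T\mapsto T(\omega)$ is a conditional expectation onto $\B(\H)\cong\B(\H)\otimes I$, and it sends $\M\tensor\A$ into $\M$.

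Let $\L$ be injective, $\BB\tensor\A\subseteq\L\subseteq\M\tensor\A$, and let $X=X^*\in\L$. For an orthonormal basis $\{\xi_j\}$ of $\H$, put $a_j(\omega)=\langle X(\omega)\zeta,\xi_j\rangle$. Then $(\tau\otimes{\rm id})(X^2)$ is the supremum in $\A$ of the finite partial sums of $\sum_j|a_j|^2$. Such a supremum agrees with the pointwise supremum outside a meager set. So $\tau(X^2(\omega))=\tau(X(\omega)^2)$ for a dense set of $\omega$. Fix such an $\omega$. By the Schwarz inequality and faithfulness of $\tau$, we have $X^2(\omega)=X(\omega)^2$. Thus $X$ is in the multiplicative domain of evaluation at $\omega$.

Let $\N=\BB\vee\{X(\omega)\}$, and let $\Phi$ be a conditional expectation from $\B(\H\otimes\K)$ onto $\L'\subseteq\BB'\tensor\A$. Then $\Psi(T)=\Phi(T\otimes I)(\omega)$ is a unital completely positive map from $\B(\H)$ into $\N'$ which fixes $\M'$ pointwise. Let $E$ be the projection onto $[\N\zeta]$. The map $T\mapsto E\Psi(T)E$ takes values in $E\N'E=J\N JE\cong J\N J$, and sends $Y\in J\N J$ to $YE$. So $J\N J$ is injective, and hence so is $\N$. By maximality, $X(\omega)\in\BB$.

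It follows that $(\psi\otimes{\rm id})(X)=0$ whenever $\psi\in\M_*$ vanishes on $\BB$. Therefore $X=(\E\otimes{\rm id})(X)\in\BB\tensor\A$, where $\E$ is the trace preserving expectation onto $\BB$.
\end{proof}

\begin{Corollary}\label{generate}
In the situation of Theorem~\ref{abelian}, let $\P$ be injective with $\M'\otimes I\subseteq\P\subseteq\BB'\tensor\A$. Then $\P\vee(I\otimes\A)=\BB'\tensor\A$.
\end{Corollary}
\begin{proof}
The left side is the weak closure of the directed union of the injective algebras $\bigoplus_j\P(I\otimes p_j)$, where $\{p_j\}$ runs over the finite partitions of the identity in $\A$. So it is injective, and it contains $\M'\tensor\A$.
\end{proof}

\subsection{On maximal injective subalgebras without central states}

The following example is not needed later. It exhibits an inclusion whose tensor square is covered by Theorem~\ref{main} but by none of the earlier results mentioned in the introduction. It is a non-ergodic variant of the boundary examples of Suzuki~\cite{Su} and Hartman and Kalantar~\cite{H-K}. The argument follows~\cite{Oz,H-K}.

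\begin{Proposition}
There is a maximal injective subalgebra $\BB$ of a separable type ${\rm II}_\infty$ factor $\M$ such that the center $\Z$ of $\BB$ is diffuse and $\M$ has no $\Z$-central normal state. In particular, there is no normal conditional expectation from $\M$ onto $\BB$.
\end{Proposition}
\begin{proof}
Let $\Gamma$ be the free group on two generators and $\partial\Gamma$ the space of infinite reduced words $x=x_1x_2\cdots$. For $t\in[\frac13,\frac12]$, let $\mu_t$ be the following Markov measure. The letter $x_1$ is uniformly distributed, and $x_{n+1}$ equals $x_n$ with probability $t$ and each of the other two admissible letters with probability $(1-t)/2$. The measure $\mu=6\int_{1/3}^{1/2}\mu_t\,dt$ is quasi-invariant. Let $\AA=L^\infty(\mu)\rtimes\Gamma$ act on $L^2(\mu)\otimes l^2(\Gamma)$, with $g\in\Gamma$ acting as $I\otimes\lambda_g$. The boundary action is amenable, so $\AA$ is injective. Put $\BB=\AA'$ and $\M=\B(L^2(\mu))\tensor\lambda(\Gamma)'$.

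Let $\P$ be injective, $\M'\subseteq\P\subseteq\AA$. Let $\Phi:\AA\to\P$ be a conditional expectation and $\E:\AA\to L^\infty(\mu)$ the canonical one. The restriction of $\E\Phi$ to $C(\partial\Gamma)$ is equivariant. So it is given by a Borel field of probability measures $\kappa_x$ on $\partial\Gamma$ with $\kappa_{gx}=g\kappa_x$ almost everywhere. Write $D(g)$ for the set of words beginning with $g$. For $m\leq n$,
\[
1-\kappa_x(D(x_1\cdots x_m))=\kappa_{x_{n+1}x_{n+2}\cdots}(D(x_n^{-1}\cdots x_m^{-1})).
\]
The chain $\mu_t$ is reversible. Hence, given $x_{n+1}x_{n+2}\cdots$, each value of $(x_m,\dots,x_n)$ has conditional probability at most $2^{m-n-1}$. The corresponding sets $D(\cdot)$ are disjoint, so the integral of the right side is at most $2^{m-n-1}$. Letting $n\to\infty$ gives $\kappa_x=\delta_x$ almost everywhere. For $f\in C(\partial\Gamma)$, the Schwarz inequality now gives $\E((\Phi(f)-f)^*(\Phi(f)-f))\leq0$. So $f=\Phi(f)\in\P$. Thus $\P=\AA$, and $\BB$ is maximal injective.

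The limiting frequency $h(x)$ of the indices $n$ with $x_{n+1}=x_n$ is a $\Gamma$-invariant function, equal to $t$ almost everywhere for $\mu_t$. So $h\otimes I\in\Z$, and $h$ has no eigenvalues. A $\Z$-central normal state on $\M$ would give a non-zero positive trace class operator on $L^2(\mu)$ commuting with $h$, which is impossible. Finally, a normal expectation onto $\BB$ followed by a normal state of $\BB$ would be $\Z$-central.
\end{proof}

\section{A substitute for the trace}

\begin{Theorem}\label{central}
Let $\M$ act on a separable Hilbert space $\H$, and let $\BB$ be a maximal injective subalgebra of $\M$ with center $\Z$. Let $\A$ be an abelian von Neumann algebra on a separable Hilbert space $\K$. If $\P$ is an injective von Neumann algebra and
\[
\M'\otimes I\subseteq\P\subseteq\BB'\tensor\A,
\]
then $\P'$ has a $(\Z\otimes I)$-central faithful normal state.
\end{Theorem}

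We will use the theorem in the following spatial form.

\begin{Corollary}\label{spatial}
Suppose in addition that $\M'$ is properly infinite. For every self-adjoint $h\in\Z\otimes I$, there is a self-adjoint $S\in\P$ such that $[\P\ker(S-h)]=\H\otimes\K$.
\end{Corollary}
\begin{proof}
Let $\varphi$ be the state given by Theorem~\ref{central}. Since $\P$ is properly infinite, $\varphi$ is the vector state of some $\xi\in\H\otimes\K$. This vector is separating for $\P'$, hence cyclic for $\P$. Since $h$ is in the centralizer of $\varphi$, the formula $SX\xi=Xh\xi$, $X\in\P'$, defines a bounded self-adjoint operator on $[\P'\xi]$. Extend it by $0$ on the orthogonal complement. Then $S\in\P''=\P$ and $S\xi=h\xi$.
\end{proof}

The proof of Theorem~\ref{central} has two parts. The first describes what happens when there are no central states. It uses a convexity argument familiar from Popa's intertwining technique~\cite{Po2}.

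\begin{Lemma}\label{signs}
Let $\Z$ be an abelian von Neumann subalgebra of $\N\subseteq\B(\H)$. Let $I-F$ be the union of the supports of all $\Z$-central normal states of $\N$. Then $F$ is a central projection of $\Z'\cap\N$. For $\xi_1,\dots,\xi_n\in F\H$ and $\delta>0$, there is a symmetry $U\in\Z$ such that
\[
|\langle UY\xi_j,\xi_k\rangle|\leq\delta\|Y\|\qquad\text{for all }Y\in\N'\text{ and }1\leq j,k\leq n.
\]
\end{Lemma}
\begin{proof}
The support of a $\Z$-central normal state commutes with $\Z$, and the set of these states is invariant under conjugation by unitary operators in $\Z'\cap\N$. This proves the first assertion. The algebra $F\N F$ has no $\Z F$-central normal state. Replacing $\N$ by $F\N F$, we may therefore assume $F=I$.

Consider the standard form of $\N$ on $L^2(\N)$, with conjugation $J$ (see~\cite{Ha}). Let $\zeta$ be the vector in the positive cone such that $\langle X\zeta,\zeta\rangle=\sum_j\langle X\xi_j,\xi_j\rangle$ for $X\in\N$. Put
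\[
s(X_1,X_2)=\langle X_1JX_2J\zeta,\zeta\rangle,\qquad X_1,X_2\in\N.
\]
This sesquilinear form is positive, because the cone is self-dual and invariant under each $XJXJ$.

We claim that $\inf s(U,U)=0$, where $U$ runs over the group of symmetries of $\Z$. Otherwise the closed convex hull of the vectors $UJUJ\zeta$ does not contain $0$. Its element $\eta$ of least norm is then non-zero and fixed by every $UJUJ$. So $\langle UXU\eta,\eta\rangle=\langle X\eta,\eta\rangle$ for all $X\in\N$ and all symmetries $U\in\Z$. The symmetries span a norm dense subspace of $\Z$, so $\eta/\|\eta\|$ gives a $\Z$-central normal state. This contradicts $F=I$.

Define contractions $C_j:L^2(\N)\to\H$ by $C_jX\zeta=X\xi_j$ for $X\in\N$, and $C_j=0$ on $[\N\zeta]^\perp$. They intertwine the two representations of $\N$. So for $Y\in\N'$, we have $C_k^*YC_j=JXJ$ for some $X\in\N$ with $\|X\|\leq\|Y\|$. By the Cauchy--Schwarz inequality,
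\[
|\langle UY\xi_j,\xi_k\rangle|=|s(U,X)|\leq s(U,U)^{1/2}\|\zeta\|\,\|Y\|.
\]
The lemma now follows from the claim.
\end{proof}

The second part exploits the fact that Corollary~\ref{generate} applies also to twisted copies of $I\otimes\A$. If central states were missing, the symmetries of Lemma~\ref{signs} would give a twisted copy which is too small to generate $\BB'\tensor\A$ together with $\P$. The construction resembles the approximate purification of mixed strategies in game theory~\cite{AKRRW}.

\begin{proof}[The proof of Theorem~\ref{central}]
Put $\AA=\BB'\tensor\A$. Let $F$ be the projection of Lemma~\ref{signs} for the inclusion $\Z\otimes I\subseteq\P'$. It suffices to prove that $F=0$. Indeed, by separability, countably many central normal states then have supports with union $I$, and a convex combination of them with positive weights is faithful.

Since $F$ is central in $(\Z\otimes I)'\cap\P'$, it belongs to $\P\vee(\Z\otimes I)\subseteq\AA$. It also commutes with $\M'\otimes I$. By Lemma~\ref{rigid} and~\eqref{tomita}, $F$ lies in $\Z\tensor\A$, the center of $\AA$.

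For $\psi\in\AA_*$ and a central element $C$ of $\AA$, write $C\psi$ for the functional $\psi(C\,\cdot\,)$. Write $\|\psi\|_\N$ for the norm of the restriction of $\psi$ to a subalgebra $\N$. Let $\V=\{\psi\in\AA_*:F\psi=\psi\}$. This space is invariant under multiplication by central elements. Each of its elements is a norm limit of finite sums of vector functionals given by vectors in the range of $F$. So Lemma~\ref{signs} gives the following property.
\begin{quote}
$(*)$ For $\psi_1,\dots,\psi_m\in\V$ and $\delta>0$, there is a symmetry $U\in\Z$ such that $\|(U\otimes I)\psi_j\|_\P<\delta$ for all $j$.
\end{quote}

From now on we use only $(*)$ and the hypotheses on $\P$. Both remain true if we enlarge $\A$ and keep $\P$ and $F$ fixed; for $(*)$, restrict the functionals to the original algebra. So we may assume that $\A=L^\infty(\{\pm1\}^{\mathbb N})$, with Haar measure, acting on its $L^2$-space. Let $w_1,w_2,\dots$ be the coordinate functions.

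Fix $\psi\in\V$ and $\epsilon>0$. We choose symmetries $U_n\in\Z$ inductively so that, with $W_n=U_n\otimes w_n$, $\N_0=\P$ and $\N_n=\P\vee\{W_1,\dots,W_n\}$,
\begin{equation}\label{step}
\|\psi\|_{\N_n}\leq\|\psi\|_{\N_{n-1}}+2^{-n}\epsilon.
\end{equation}
Suppose $U_1,\dots,U_{n-1}$ have been chosen. Let $p_1,\dots,p_m$ be the minimal projections of the unital algebra generated by $W_1,\dots,W_{n-1}$. They are central in $\AA$, and $\N_{n-1}=\bigoplus_j\P p_j$. The map $\P\to\P p_j$ sends the unit ball onto the unit ball, so $\|\psi\|_{\N_{n-1}}=\sum_j\|p_j\psi\|_\P$. In the same way, for any choice of $U_n$,
\begin{align*}
\|\psi\|_{\N_n}
&=\sum_j\Big(\big\|\tfrac12(I+W_n)p_j\psi\big\|_\P+\big\|\tfrac12(I-W_n)p_j\psi\big\|_\P\Big)\\
&\leq\|\psi\|_{\N_{n-1}}+\sum_j\|(U_n\otimes I)(I\otimes w_n)p_j\psi\|_\P.
\end{align*}
Applying $(*)$ to the functionals $(I\otimes w_n)p_j\psi$, we find $U_n$ satisfying~\eqref{step}.

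Next we show that $\bigcup_n\N_n$ is weakly dense in $\AA$. The functions $w_\alpha=\prod_{n\in\alpha}w_n$, for finite $\alpha\subseteq\mathbb N$, form an orthonormal basis. Define a symmetry $V$ by
\[
V(\xi\otimes w_\alpha)=\Big(\prod_{n\in\alpha}U_n\Big)\xi\otimes w_\alpha,\qquad\xi\in\H.
\]
Then $V$ commutes with $\BB'\otimes I$, and $V(I\otimes w_n)V=W_n$. Hence $V\AA V=\AA$, and $V\P V$ is an injective algebra between $\M'\otimes I$ and $\AA$. By Corollary~\ref{generate}, $V\P V\vee(I\otimes\A)=\AA$. Conjugating by $V$ gives $\P\vee\{W_1,W_2,\dots\}=\AA$, as required.

By Kaplansky's density theorem and~\eqref{step}, $\|\psi\|\leq\|\psi\|_\P+\epsilon$. As $\epsilon$ was arbitrary, $\|\psi\|=\|\psi\|_\P$ for every $\psi\in\V$. So for every $\psi\in\V$ and every symmetry $U\in\Z$,
\[
\|\psi\|=\|(U\otimes I)\psi\|=\|(U\otimes I)\psi\|_\P.
\]
By $(*)$, the right side can be made arbitrarily small. Thus $\V=\{0\}$ and $F=0$.
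\end{proof}

\section{Maximal injective subalgebras in tensor products}

\subsection{Separable von Neumann algebras}

\begin{Theorem}\label{main}
Let $\BB_1\subseteq\M_1$ and $\BB_2\subseteq\M_2$ be maximal injective subalgebras of von Neumann algebras with separable preduals. Then $\BB_1\tensor\BB_2$ is maximal injective in $\M_1\tensor\M_2$.
\end{Theorem}

By induction, the same holds for finitely many tensor factors. Taking commutants gives the following form of the theorem.

\begin{Corollary}
If $\AA_i$ is a separable minimal injective extension of $\N_i$, $i=1,2$, then $\AA_1\tensor\AA_2$ is a minimal injective extension of $\N_1\tensor\N_2$.
\end{Corollary}

We fix notation for this subsection. Represent $\M_i$ on a separable Hilbert space $\H_i$ so that $\M_i'$ is properly infinite. Let $\Z_i$ be the center of $\BB_i$, and put
\begin{gather*}
\H=\H_1\otimes\H_2,\qquad\M=\M_1\tensor\M_2,\qquad\BB=\BB_1\tensor\BB_2,\qquad\Z=\Z_1\tensor\Z_2,\\
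\AA_1=\BB_1'\tensor\Z_2,\qquad\AA_2=\Z_1\tensor\BB_2'.
\end{gather*}
The algebras $\AA_1$ and $\AA_2$ commute, generate $\BB'$, and have the same center $\Z$. By Lemma~\ref{rigid} and~\eqref{tomita},
\begin{equation}\label{relcomm}
\AA_1=\BB'\cap(I\otimes\M_2')',\qquad\AA_2=\BB'\cap(\M_1'\otimes I)'.
\end{equation}
We also regard $\Z_i$ as a subalgebra of $\Z$, and we fix a self-adjoint generator $h_i$ of $\Z_i$.

Write $\Z_i=L^\infty(\Omega_i,\mu_i)$ and $\H_i=\int^\oplus\H_i(x_i)\,d\mu_i(x_i)$ over a standard probability space. Then $\H$ is the direct integral of the spaces $\H_1(x_1)\otimes\H_2(x_2)$ over $x=(x_1,x_2)$, with respect to $\mu_1\times\mu_2$. Elements of $\AA_1$ have fibers of the form $S(x)\otimes I$, and elements of $\AA_2$ have fibers of the form $I\otimes T(x)$.

Three lemmas precede the proof of Theorem~\ref{main}.

\begin{Lemma}\label{eigen}\leavevmode
\begin{enumerate}
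\item Let $S(x)$ be a bounded measurable field of self-adjoint operators on separable Hilbert spaces. There is a sequence of bounded measurable real functions $k_n$ such that every eigenvalue of $S(x)$ is one of the numbers $k_n(x)$.
\item If $S\in\AA_1$ and $T\in\AA_2$ are self-adjoint, there is a sequence of self-adjoint $k_n\in\Z$ such that $\ker(S-T)\subseteq[\,\bigcup_n\ker(S-k_n)]$.
\end{enumerate}
\end{Lemma}
\begin{proof}
1. Suppose $\|S(x)\|\leq C$ for all $x$. Let $\{\xi_j(x)\}$ be a sequence of measurable vector fields which is total in each fiber, and put $f_{j,x}(t)=\|\chi_{(-\infty,t]}(S(x))\xi_j(x)\|^2$. For rational $c>0$, the function
\[
k_{j,c}(x)=\inf\big(\{t:f_{j,x}(t)\geq c\}\cup\{C\}\big)
\]
is bounded and measurable. If $\lambda$ is an eigenvalue of $S(x)$, then some $f_{j,x}$ jumps at $\lambda$. For $c$ inside the jump, $k_{j,c}(x)=\lambda$.

2. Take $k_n$ as in 1 for the field $S(x)$. A vector in the kernel of $S(x)\otimes I-I\otimes T(x)$ can be viewed as a Hilbert--Schmidt operator $K:\overline{\H_2(x_2)}\to\H_1(x_1)$ with $S(x)K=K\overline{T(x)}$. The compact operator $KK^*$ commutes with $S(x)$. So the range of $K$ lies in the closed span of the eigenvectors of $S(x)$. This proves the inclusion in each fiber. Kernel projections and countable unions of projections are computed fiberwise, so 2 follows.
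\end{proof}

\begin{Lemma}\label{partial}
Let $p,q$ be projections in $\Z$, and let $\theta$ be a $*$-isomorphism from $\BB'p$ onto $\BB'q$ such that $\theta(Xp)=Xq$ for all $X\in\M'$. Then $\theta(Yp)=Yq$ for all $Y\in\BB'$.
\end{Lemma}
\begin{proof}
By~\eqref{relcomm}, $\theta(\AA_ip)=\AA_iq$ for $i=1,2$. Let $p_0\leq p$ be a non-zero projection in $\Z$. We first find a non-zero projection $r\leq p_0$ in $\Z$ such that
\begin{equation}\label{straight}
\theta(\Z_2r)=\Z_2\theta(r).
\end{equation}

The algebra $\P=\theta((I\otimes\BB_2')p)\oplus\AA_2(I-q)$ is injective and lies between $I\otimes\M_2'$ and $\AA_2$. Apply Corollary~\ref{spatial} to $\BB_2\subseteq\M_2$, with $\A=\Z_1$. We get a self-adjoint $S\in\P$ such that the kernel projection of $S-h_2$ has central support $I$ in $\AA_2$. Write
\[
Sq=\theta((I\otimes T)p),\qquad h_2q=\theta(a),
\]
where $T\in\BB_2'$ and $a\in\Z p$ are self-adjoint. The kernel projection of $(I\otimes T)p-a$, taken in $\AA_2p$, has central support $p$. So $a(x_1,x_2)$ is an eigenvalue of $T(x_2)$ almost everywhere on $p$. Apply Lemma~\ref{eigen}(1) to the field $T(x_2)$ on $\Omega_2$. It gives $k\in\Z_2$ and a non-zero projection $r\leq p_0$ in $\Z$ such that $ar=kr$. Then $h_2\theta(r)=\theta(kr)$, so $\Z_2\theta(r)\subseteq\theta(\Z_2r)$.

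This inclusion passes to subprojections of $r$ in $\Z$. The same argument, applied to $\theta^{-1}$ and $\theta(r)$, gives the opposite inclusion after shrinking $r$. This proves~\eqref{straight}.

Let $r_2$ and $s_2$ be the smallest projections in $\Z_2$ which dominate $r$ and $\theta(r)$, respectively. Then $\Z_2r_2\cong\Z_2r$ and $\Z_2s_2\cong\Z_2\theta(r)$. By~\eqref{straight}, there is a $*$-isomorphism $\sigma:\Z_2r_2\to\Z_2s_2$ with $\theta(br)=\sigma(b)\theta(r)$ for $b\in\Z_2r_2$. The map
\[
\beta=({\rm id}\otimes\sigma^{-1})\circ\theta|_{\AA_1r}
\]
is a $*$-isomorphism from $\AA_1r$ onto $\AA_1\beta(r)$, and $\beta(r)\in\Z$. By construction, $\beta(Xr)=X\beta(r)$ for $X\in\M_1'\otimes I$ and for $X\in I\otimes\Z_2$, hence for all $X\in\M_1'\tensor\Z_2$. By Theorem~\ref{abelian} and Lemma~\ref{rigid}(2), $\beta$ is the identity. So $\theta={\rm id}\otimes\sigma$ on $\AA_1r$, and therefore
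\[
\theta((Y\otimes I)r)=(Y\otimes I)\theta(r)\qquad\text{for all }Y\in\BB_1'.
\]

Since $p_0$ was arbitrary, a maximal orthogonal family of projections $r$ with this last property has sum $p$. Thus $\theta(Yp)=Yq$ for $Y\in\BB_1'\otimes I$. By symmetry the same holds for $Y\in I\otimes\BB_2'$, and these two algebras generate $\BB'$.
\end{proof}

For finite algebras, the next lemma follows from Corollary 5.6 of~\cite{FSWW}.

\begin{Lemma}\label{groupoid}
If $X\in\M$ satisfies $X\BB X^*\subseteq\BB$ and $X^*\BB X\subseteq\BB$, then $X\in\BB$.
\end{Lemma}
\begin{proof}
Let $X=V|X|$ be the polar decomposition, $E=V^*V$ and $F=VV^*$. By Lemma 2.11 of~\cite{Fa2}, the hypotheses imply that $|X|,E,F\in\BB$ and $V(E\BB E)V^*=F\BB F$. Taking commutants, $V(\BB'E)V^*=\BB'F$. Let $p,q\in\Z$ be the central supports of $E,F$ in $\BB$. Since $\BB'p\cong\BB'E$ and $\BB'q\cong\BB'F$, there is a $*$-isomorphism $\theta:\BB'p\to\BB'q$ with
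\[
\theta(Yp)F=VYV^*,\qquad Y\in\BB'.
\]
For $Y\in\M'$ the right side is $YF$, so $\theta(Yp)=Yq$. By Lemma~\ref{partial}, $VYV^*=YF$ for all $Y\in\BB'$. Multiplying on the right by $V$ gives $VY=YV$. So $V\in\BB$.
\end{proof}

\begin{proof}[The proof of Theorem~\ref{main}]
Let $\L$ be an injective von Neumann algebra with $\BB\subseteq\L\subseteq\M$, and put $\P_i=\L'\cap\AA_i$. By Lemma~\ref{induced}, $\P_1$ and $\P_2$ are injective and contain $\M_1'\otimes I$ and $I\otimes\M_2'$, respectively. By Corollary~\ref{generate},
\begin{equation}\label{gen}
\P_1\vee\{h_2\}=\AA_1,\qquad\P_2\vee\{h_1\}=\AA_2.
\end{equation}
So $\L'\vee\{h_1\}$ contains $\AA_2$, hence $h_2$, hence $\AA_1$. It therefore equals $\BB'$, that is,
\begin{equation}\label{comm}
\L\cap\{h_1\}'=\BB.
\end{equation}
We will show that $h_1$ commutes with $\L$.

By Corollary~\ref{spatial}, there are self-adjoint $S_i\in\P_i$ such that the projections $E_i\in\AA_i$ onto $\ker(S_i-h_i)$ satisfy $[\P_iE_i\H]=\H$, $i=1,2$.

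We claim that there is a self-adjoint $T\in\P_2$ such that
\begin{equation}\label{transfer}
TE_2=h_1E_2.
\end{equation}
Let $\R=\P_1\vee\{S_2\}\subseteq\L'$. The projection $E_2$ commutes with $\AA_1$ and with $S_2$, and $S_2E_2=h_2E_2$. By~\eqref{gen}, $\R E_2=\AA_1E_2$. So $h_1E_2$ belongs to the center of $\R E_2$. The induction $\R\to\R E_2$ maps the center onto the center. Hence~\eqref{transfer} holds for some self-adjoint central element $T$ of $\R$. This $T$ lies in $\L'$ and commutes with $\M_1'\otimes I\subseteq\R$. By~\eqref{relcomm}, $T\in\P_2$, which proves the claim.

Since $\AA_1$ and $\AA_2$ commute, $E=E_1E_2$ is a projection, and
\[
[\L'E\H]\supseteq[\P_1E_1\P_2E_2\H]=\H.
\]
Choose a sequence of unit vectors $\xi_1,\xi_2,\dots$ which is total in $E\H$. Let $\B(\H)$ act diagonally on $\H\oplus\H\oplus\cdots$, and put $\xi=\bigoplus_n2^{-n/2}\xi_n$. Then $\varphi(X)=\langle X\xi,\xi\rangle$ is a faithful normal state of $\L$. Since $S_1,S_2,T\in\L'$, for $X\in\L$ we have
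\begin{equation}\label{twice}
S_1X\xi=Xh_1\xi=TX\xi,\qquad S_2X\xi=Xh_2\xi.
\end{equation}
In particular, $\varphi(Xh_i)=\langle X\xi,S_i\xi\rangle=\varphi(h_iX)$ for $i=1,2$. So $\varphi$ is $\Z$-central.

Let $\zeta$ be the cyclic vector of $L^2(\L,\varphi)$ and $J$ the modular conjugation. For $a\in\Z$, the operator $\rho(a)=Ja^*J$ is given by $\rho(a)X\zeta=Xa\zeta$. Define an isometry $W$ on $L^2(\L,\varphi)$ by $WX\zeta=X\xi$. By~\eqref{twice}, its range lies in $\ker(S_1-T)$. By Lemma~\ref{eigen}(2), there are self-adjoint $k_n\in\Z$ such that the range of $W$ lies in the closed span of the spaces $\ker(S_1-k_n)$. Also by~\eqref{twice},
\[
W(\rho(h_1)-k_n)=(S_1-k_n)W.
\]
Taking adjoints, we see that $W^*$ maps $\ker(S_1-k_n)$ into $\ker(\rho(h_1)-k_n)$. Let $F_n$ be the projection onto the latter space. Since $W^*W=I$, we get $\bigvee_nF_n=I$.

The projection $G_m=JF_mJ$ has range $\ker(h_1-\rho(k_m))$, and $\bigvee_mG_m=I$. All these projections lie in the abelian algebra $\Z\vee\rho(\Z)$. Hence
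\begin{equation}\label{span}
\bigvee_{n,m}F_nG_m=I.
\end{equation}

Let $X\in\L$. By the mean ergodic theorem,
\[
F_nX\zeta=\lim_{N\to\infty}\Big(\frac1N\int_0^Ne^{itk_n}Xe^{-ith_1}\,dt\Big)\zeta.
\]
The averages lie in the ball of radius $\|X\|$ in $\L$, which is weakly compact. So $F_n\L\zeta\subseteq\L\zeta$. Averaging $e^{ith_1}Xe^{-itk_m}$ shows in the same way that $G_m\L\zeta\subseteq\L\zeta$. Thus $F_nG_mX\zeta=Y\zeta$ for some $Y\in\L$. Since $\zeta$ is separating,
\[
Yh_1=k_nY,\qquad h_1Y=Yk_m.
\]
As $k_n$ and $k_m$ are central in $\BB$, for every $B\in\BB$ we have
\[
Y^*BYh_1=Y^*k_nBY=h_1Y^*BY,\qquad h_1YBY^*=YBk_mY^*=YBY^*h_1.
\]
By~\eqref{comm}, $Y^*\BB Y\subseteq\BB$ and $Y\BB Y^*\subseteq\BB$. By Lemma~\ref{groupoid}, $Y\in\BB$.

Now~\eqref{span} shows that $\BB\zeta$ is dense in $L^2(\L,\varphi)$. The operators $h_1$ and $\rho(h_1)$ agree on $\BB\zeta$, so they are equal. Therefore $h_1X=Xh_1$ for all $X\in\L$, and $\L=\BB$ by~\eqref{comm}.
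\end{proof}

\subsection{Infinite tensor products and nonseparable algebras}

When normal conditional expectations exist, maximality of one subalgebra already controls the corresponding tensor factor. The proof is a continuous version of Fang's argument for atomic centers (\cite{Fa1}, Theorem 4.1), of the kind suggested after that theorem.

\begin{Theorem}\label{absorb}
Let $\M_1$ be separable or tracial, and let $\BB_1$ be a maximal injective subalgebra which is the range of a faithful normal conditional expectation on $\M_1$. Let $\BB_2\subseteq\M_2$ be any inclusion such that $\BB_2'\cap\M_2$ is the center $\Z_2$ of $\BB_2$ and $\M_2$ has a $\Z_2$-central faithful normal state. If $\L$ is injective and $\BB_1\tensor\BB_2\subseteq\L\subseteq\M_1\tensor\M_2$, then $\L\subseteq\BB_1\tensor\M_2$.
\end{Theorem}

\begin{Corollary}\label{infinite}
Let $\{\M_i\}_{i\in\Lambda}$ be any family of von Neumann algebras, each separable or tracial, with faithful normal states $\varphi_i$. Let $\BB_i$ be maximal injective in $\M_i$ and the range of a $\varphi_i$-preserving normal conditional expectation $\E_i$. Then the algebra $\overline{\bigotimes}_i\BB_i$ generated by the $\BB_i$ is maximal injective in $\overline{\bigotimes}_i(\M_i,\varphi_i)$.
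\end{Corollary}
\begin{proof}
For $\alpha\subseteq\Lambda$, let $\M_\alpha$ and $\BB_\alpha$ denote the tensor products over $\alpha$. Each $\BB_\alpha$ is injective. For finite $\alpha$, let $\Phi_\alpha$ be the expectation from $\M_\Lambda$ onto $\M_\alpha$ which preserves the product state. Then $\Phi_\alpha(X)\to X$ strongly for all $X\in\M_\Lambda$.

Fix $i$ and put $\gamma=\Lambda\setminus\{i\}$. If $X\in\BB_\gamma'\cap\M_\gamma$ and $\alpha\subseteq\gamma$ is finite, then $\Phi_\alpha(X)\in\BB_\alpha'\cap\M_\alpha\subseteq\BB_\alpha$ by Lemma~\ref{rigid} and~\eqref{tomita}. So $\BB_\gamma'\cap\M_\gamma$ is the center of $\BB_\gamma$. The product state is central for this algebra, since it is preserved by $\bigotimes_{j\in\gamma}\E_j$.

Let $\L$ be injective, $\BB_\Lambda\subseteq\L\subseteq\M_\Lambda$, and let $X\in\L$. By Theorem~\ref{absorb}, $(\E_i\otimes{\rm id})(X)=X$ for every $i$. So for finite $\alpha$, the element $\Phi_\alpha(X)$ is fixed by $\bigotimes_{i\in\alpha}\E_i$ and lies in $\BB_\alpha$. Hence $X\in\BB_\Lambda$.
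\end{proof}

Trace preserving expectations always exist. So we obtain the following corollary, which answers Popa's question as he posed it, without separability.

\begin{Corollary}
Let $\{(\M_i,\tau_i)\}$ be any family of von Neumann algebras with faithful normal tracial states, for instance type ${\rm II}_1$ factors. If $\BB_i$ is maximal injective in $\M_i$ for each $i$, then $\overline{\bigotimes}_i\BB_i$ is maximal injective in $\overline{\bigotimes}_i(\M_i,\tau_i)$.
\end{Corollary}

For the proof of Theorem~\ref{absorb}, choose a faithful normal state $\varphi_1$ on $\M_1$ which is preserved by the expectation onto $\BB_1$, and a $\Z_2$-central faithful normal state $\varphi_2$ on $\M_2$. Let $\M_i$ act on $\H_i=L^2(\M_i,\varphi_i)$, with cyclic vector $\zeta_i$ and modular conjugation $J_i$.

\begin{Lemma}\label{hom}
Let $\A$ be an abelian von Neumann algebra on a Hilbert space $\K$. Let $\theta:\BB_1'\to\BB_1'\tensor\A$ be a normal $*$-homomorphism, and put $q=\theta(I)$. If $\theta(Y)=(Y\otimes I)q$ for all $Y\in\M_1'$, then the same holds for all $Y\in\BB_1'$.
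\end{Lemma}
\begin{proof}
Taking adjoints in the hypothesis shows that $q$ commutes with $\M_1'\otimes I$. So $q$ is central in $\AA=\BB_1'\tensor\A$.

Let $E\in\BB_1'$ be the projection onto $[\BB_1\zeta_1]$. Its central support in $\BB_1'$ is $I$, since $\zeta_1$ is cyclic for $\M_1'$. Because the expectation preserves $\varphi_1$, the conjugation $J_1$ restricts to the modular conjugation of $\BB_1$ on $E\H_1$. Thus $E\BB_1'E=J_1\BB_1J_1E\cong J_1\BB_1J_1$. So there is a normal completely positive map $\Psi:\BB_1'\to J_1\BB_1J_1\subseteq\M_1'$ such that $EYE=\Psi(Y)E$.

The formula $\pi(Y\otimes a)=\theta(Y)(I\otimes a)$ defines a representation of the algebraic tensor product of $\BB_1'$ and $\A$ on $q(\H_1\otimes\K)$. If $\eta$ is in the range of $\theta(E)$, then
\[
\langle\pi(Y\otimes a)\eta,\eta\rangle
=\langle\theta(EYE)(I\otimes a)\eta,\eta\rangle
=\langle(\Psi(Y)\otimes a)\eta,\eta\rangle.
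\]
This functional extends to a normal positive functional on $\AA$. So the cyclic subrepresentation generated by $\eta$ extends normally to $\AA$. These cyclic subspaces span $q(\H_1\otimes\K)$, because $\theta$ is normal and $E$ has central support $I$. Hence $\pi$ extends to a normal $*$-homomorphism from $\AA$ into $\AA q$, with $\pi(X)=Xq$ for $X\in\M_1'\tensor\A$.

The algebra $\pi(\AA)\oplus\AA(I-q)$ is injective and contains $\M_1'\tensor\A$. By Theorem~\ref{abelian}, $\pi(\AA)=\AA q$. Write $\ker\pi=\AA(I-p)$, with $p$ a central projection. Lemma~\ref{rigid}(2), applied to $\pi:\AA p\to\AA q$, gives $p=q$ and $\pi(X)=Xq$ for all $X\in\AA$.
\end{proof}

\begin{proof}[The proof of Theorem~\ref{absorb}]
Let $\P_1$ be as in Lemma~\ref{induced}, and let $\C$ be the abelian algebra $\Z_2\vee J_2\Z_2J_2$. Put
\[
\R=\P_1\vee(I\otimes J_2\Z_2J_2)\subseteq\L'\cap(\BB_1'\tensor\C).
\]
Let $G$ be the projection onto $\H_1\otimes[\Z_2\zeta_2]$. For $a\in\Z_2$, the operators $J_2a^*J_2$ and $a$ agree on $[\Z_2\zeta_2]$. So $G$ commutes with $\BB_1'\tensor\C$, and Corollary~\ref{generate} gives $\R G=(\BB_1'\tensor\Z_2)G$.

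Let $q$ be the central support of $G$ in $\R'$, so that $\R q\cong\R G$. There is then a normal $*$-homomorphism $\theta:\BB_1'\to\R q$ determined by $\theta(Y)G=(Y\otimes I)G$. If $Y\in\M_1'$, then $Y\otimes I\in\R$, so $\theta(Y)=(Y\otimes I)q$. By Lemma~\ref{hom}, with $\A=\C$, this holds for all $Y\in\BB_1'$.

Let $X\in\L$ and $Y\in\BB_1'$. Since $X$ commutes with $\theta(Y)$ and $q$,
\[
X(Y\otimes I)G=X\theta(Y)G=(Y\otimes I)qXG=(Y\otimes I)XG.
\]
So the commutator of $X$ and $Y\otimes I$ vanishes on $\H_1\otimes\zeta_2$. It commutes with $I\otimes\M_2'$, and $\zeta_2$ is cyclic for $\M_2'$. Hence it is $0$. By~\eqref{tomita}, $X\in\BB_1\tensor\M_2$.
\end{proof}

\end{document}
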